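\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}\newtheorem{Theorem}{Theorem}
\theoremstyle{plain}\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{plain}\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{plain}\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}\newtheorem{Remark}[Theorem]{Remark}

\def\N{{\mathbb N}}   \def\Z{{\mathbb Z}}   \def\C{{\mathbb C}}
\def\Gm{{\mathbb G}_m}
\def\CO{{\mathcal O}} \def\CG{{\mathcal G}} \def\CS{{\mathcal S}}
\def\End{\mathrm{End}}  \def\Hom{\mathrm{Hom}}  \def\Irr{\mathrm{Irr}}
\def\Id{\mathrm{Id}}    \def\op{\mathrm{op}}    \def\tenk{\otimes_k}

\title{On the Auslander--Reiten conjecture for block algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a stable equivalence of Morita type between a block
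algebra $B$ and an arbitrary finite-dimensional algebra preserves the
number of non-projective simple modules if $B$ is a nilpotent block, a
$2$-block with a normal abelian defect group, a block with a normal
abelian defect group of odd rank or with normal abelian defect group and
abelian inertial quotient, or a block of odd weight of a symmetric
group. The main tool is the signature of an invertible Hermitian matrix
attached to a graded stable equivalence.
\end{abstract}

Throughout, $k$ denotes an algebraically closed field of prime
characteristic $p$. Algebras over $k$ and their modules are
finite-dimensional. Two algebras $A$, $B$ are {\it stably equivalent of
Morita type} \cite{Broue} if there are an $A$-$B$-bimodule $M$ and a
$B$-$A$-bimodule $M'$, projective on either side, such that
$M\otimes_BM'$ and $M'\otimes_AM$ are isomorphic to the direct sum of
$A$, respectively $B$, and a projective bimodule. The {\it
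Auslander--Reiten conjecture} \cite{ARS} predicts that stably equivalent
algebras have the same number of isomorphism classes of non-projective
simple modules. We consider only stable equivalences of Morita type, and
we say that {\it the conjecture holds for $B$} if it holds for every such
equivalence between $B$ and any other algebra.

For blocks this is a question on Hochschild cohomology. A stable
equivalence of Morita type between symmetric algebras without simple
direct factors preserves $HH^n$ for $n>0$, by \cite{Xi}. It preserves the
dimension of $HH^0$ if and only if it preserves the number of simple
modules, by \cite{LZZ}. Degree zero is also the exceptional degree in the
work of Kessar and Linckelmann \cite{KL11}, who bound $\dim_k(HH^n(B))$ in
terms of the defect of a block $B$: positive degrees are reached by
transfer from $p$-local subgroups, while degree zero rests on the
Brauer--Feit theorem. We show here that for large classes of blocks the
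stable equivalence class does determine the dimension in degree zero.

\begin{Theorem} \label{main}
Let $B$ be a block algebra of a finite group over $k$. The
Auslander--Reiten conjecture holds for $B$ in each of the following cases.
\begin{enumerate}
\item[\rm(i)] $B$ is nilpotent; for instance, $B=kP$ for a finite
$p$-group $P$.
\item[\rm(ii)] $B$ has a normal abelian defect group $D$ and inertial
quotient $E$, and the $kE$-module $k\otimes_\Z D$ has a simple direct
summand of odd dimension. For $D\neq 1$ the last condition is automatic
if $p=2$, or $D$ has odd rank, or $E$ is abelian, or $|E|$ is odd.
\item[\rm(iii)] $B$ is a block of odd weight of a symmetric group.
\item[\rm(iv)] $B\cong B_1\tenk B_2$, where $B_1$ is as in {\rm(ii)} or
{\rm(iii)} and $B_2$ is any block algebra.
\end{enumerate}
\end{Theorem}

The conjecture is known for algebras of finite representation type
\cite{MV} and for special biserial algebras \cite{AnZv}, among others. The
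blocks in theorem \ref{main} are in general wild, and nothing is assumed
about the second algebra. Proofs of Donovan's conjecture and of the
numerical form of Alperin's weight conjecture have recently been announced
\cite{OA1}, \cite{OA2}. These do not apply to an algebra which is merely
stably equivalent to a block. We use neither them nor the classification
of finite simple groups.

Parts (ii), (iii), (iv) follow from a criterion in which no groups appear.
Let $\CO$ be a complete discrete valuation ring with residue field $k$,
uniformiser $\pi$ and quotient field $K$. A {\it lift} of a $k$-algebra $B$
is an $\CO$-algebra $\hat B$, free of finite rank over $\CO$, with
$\hat B/\pi\hat B\cong B$; we write $K\hat B=K\otimes_\CO\hat B$. If $B$ is
$\Z$-graded, a {\it $\Z/N$-graded lift} is a lift with a $\Z/N$-grading
which induces the given grading of $B$ taken modulo $N$. For $N=1$ this is
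just a lift. A symmetrising form of $B$ has {\it degree} $a$ if it vanishes
on all homogeneous components of $B$ of degree different from $a$.

\begin{Theorem} \label{criterion}
Let $B$ be an indecomposable $\Z$-graded $k$-algebra with a symmetrising
form of degree $a$. Let $N$ be a positive integer such that $a/N$ is an odd
integer, and suppose that $B$ has a $\Z/N$-graded lift $\hat B$ with
$K\hat B$ semisimple. Then the Auslander--Reiten conjecture holds for $B$.
\end{Theorem}

Together with the results of \cite{Xi} and \cite{LZZ} quoted above, the two
theorems give the following. In particular, if $B$ is a block, then the
bounds of \cite{KL11} are valid for $A$ in all degrees.

\begin{Corollary} \label{HH}
Let $B$ be a non-simple algebra as in theorem \ref{main} or theorem
\ref{criterion}, and let $A$ be an algebra without simple direct factors
which is stably equivalent of Morita type to $B$. Then
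$\dim_k(HH^n(A))=\dim_k(HH^n(B))$ for all $n\geq 0$.
\end{Corollary}

\begin{Remark} \label{credit}
The closest earlier work is that of Rouquier \cite{Rou}, who showed that
gradings can be transferred along stable equivalences of Morita type, and
used this to study such equivalences. Lemma \ref{grading} below is a form
of his result. A transferred grading need not be non-negative, and this
prevents one from reading off the number of simple modules from the graded
Cartan determinant. We use signatures instead; the argument is modelled on
the Levine--Tristram signatures of knots \cite{Lev}. The proof of theorem
\ref{main} (i) combines a lifting lemma with Brou\'e's partial isometry
\cite{Broue} and Feit's coherence argument \cite{Feit}. Partial isometries
were used to count the simple modules of stably equivalent blocks in
\cite{KL10}, for instance.
\end{Remark}

Gradings are $\Z$-gradings unless stated otherwise. For a graded vector
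space $V$ set $[V]=\sum_s\dim_k(V_s)q^s$. We write $u\mapsto\bar u$ for the
involution $q\mapsto q^{-1}$ of $\Z[q,q^{-1}]$, and $U^*$ for the conjugate
transpose of a matrix $U$. The $k$-dual $V^\vee$ is graded so that
$[V^\vee]=\overline{[V]}$. For $u\in\N_0[q,q^{-1}]$ we denote by $u\cdot V$
the direct sum of shifted copies of $V$ with $[u\cdot V]=u[V]$.

We use the following standard facts from \cite{GoGr}. Graded modules
satisfy the Krull--Schmidt theorem. An indecomposable graded module is
indecomposable as an ungraded module, and its grading is unique up to
shift. Projective modules can be graded, and a graded module which is
projective is projective in the graded category.

A graded algebra $B$ has a symmetrising form of degree $a$ if and only if
$B\cong q^a\cdot B^\vee$ as graded bimodules. Thus an indecomposable graded
symmetric algebra has such a form for some $a$. The endomorphism algebra of
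a graded projective $B$-module then also has a symmetrising form of degree
$a$, namely the composite of the Hattori--Stallings trace with the form of
$B$.

From now on let $B$ be an indecomposable non-simple symmetric algebra, and
let $A$ be stably equivalent of Morita type to $B$. We may discard the
simple direct factors of $A$. Then $A$ is indecomposable and symmetric by
\cite{Liu}, and by \cite{DMV} the bimodules can be chosen such that
$M'=M^\vee$. Neither algebra has a projective simple module. We denote by
$m$ and $n$ the numbers of isomorphism classes of simple modules of $A$ and
$B$; the aim is to show that $m=n$. Set
$$A'=\End_{B^\op}(M)\cong M\otimes_BM^\vee,\qquad
B'=\End_A(M)^\op\cong M^\vee\otimes_AM .$$
By \cite[Lemma 4]{KL11}, an algebra homomorphism whose source is isomorphic
to a bimodule summand of its target is split injective as a bimodule map.
Hence $A$ is a subalgebra of $A'$, $B$ is a subalgebra of $B'$, and
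$$X=A'/A,\qquad Y=B'/B$$
are projective bimodules over $A$ and $B$, respectively. Since
$A\tenk A^\op$ is self-injective, we have
\begin{equation} \label{vanish}
HH^i(A;X)=\{0\}\qquad\text{for all } i>0 .
\end{equation}
The next two lemmas use this for $i=1$ and $i=2$.

\begin{Lemma} \label{grading}
Suppose that $B$ is graded. After multiplying all degrees in $B$ by a
suitable positive integer, there are gradings on $A$ and $M$ such that $M$
is a graded $A$-$B$-bimodule.
\end{Lemma}

\begin{proof}
Choose any grading on the projective right $B$-module $M$. This defines
actions of $\Gm$ on $M$ and on $A'$. The connected algebraic group
$\CG=(A')^\times\rtimes\Gm$ then acts on $M$, semilinearly over $B$, and by
conjugation on $A'$.

Let $\CS$ be the closed subscheme of the Grassmannian of $A'$ which
parametrises the subspaces of dimension $\dim_k(A)$ that are closed under
multiplication. Its tangent space at $A$ is the space of derivations
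$A\to X$. By (\ref{vanish}) these are all inner, so this tangent space is
the image of the differential of the orbit map $(A')^\times\to\CS$.
Therefore the $(A')^\times$-orbit of $A$ has the same dimension as the
$\CG$-orbit. The latter is irreducible, and the $(A')^\times$-orbits in it
are permuted transitively by $\CG$. They are therefore all dense, so there
is only one.

It follows that the stabiliser of $A$ in $\CG$ maps onto $\Gm$, and hence
so does one of its maximal tori. Thus the stabiliser has a cocharacter
whose image in $\Gm$ is $t\mapsto t^c$ for some $c>0$. This cocharacter
defines a new grading on $M$. It is compatible with the grading of $B$
multiplied by $c$, and it makes $A$ a graded subalgebra of $A'$.
\end{proof}

\begin{Lemma} \label{lift}
Suppose that $A$, $B$, $M$ are graded, and let $\hat B$ be a $\Z/N$-graded
lift of $B$. There are a $\Z/N$-graded lift $\hat A$ of $A$ and an
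$\hat A$-$\hat B$-bimodule $\hat M$ lifting $M$, projective on either side,
such that
$$\End_{\hat B^\op}(\hat M)\cong\hat A\oplus\hat X,\qquad
\End_{\hat A}(\hat M)^\op\cong\hat B\oplus\hat Y$$
as bimodules, with $\hat X$ and $\hat Y$ projective. If $K\hat B$ is
semisimple, then so is $K\hat A$.
\end{Lemma}

\begin{proof}
In this proof all gradings are taken modulo $N$. Lift $M$ to a graded
projective right $\hat B$-module $\hat M$. Then
$\hat A'=\End_{\hat B^\op}(\hat M)$ is a graded lift of $A'$.

Suppose that $A_j$ is a graded direct summand of the $\CO/\pi^j$-module
$\hat A'/\pi^j\hat A'$ which lifts $A$ and is closed under multiplication.
Lift $A_j$ to a graded direct summand $L$ of $\hat A'/\pi^{j+1}\hat A'$.
For $x,y\in L$, the class of $xy$ modulo $L$ is divisible by $\pi^j$, and it
depends only on the images of $x$ and $y$ in $A$. This defines a map
$\gamma:A\tenk A\to X$ of degree zero, which is a Hochschild cocycle
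because $\hat A'$ is associative. By (\ref{vanish}) there is a linear map
$f:A\to X$ of degree zero with $\gamma(x,y)=xf(y)-f(xy)+f(x)y$. Lift $f$ to
a map $\tilde f:A\to A'$ of degree zero. The elements $x-\pi^j\tilde f(x)$,
with $x\in L$, form a graded direct summand $A_{j+1}$ which lifts $A_j$ and
is closed under multiplication.

In the limit we obtain a graded direct summand $\hat A$ of the $\CO$-module
$\hat A'$ which lifts $A$ and is closed under multiplication. It contains
an element $x\equiv1$ modulo $\pi$. Since $x^{-1}\in\CO[x]$, it contains
$1$.

A lattice whose reduction modulo $\pi$ is projective is itself projective.
This applies to the $\hat A$-module $\hat M$ and to the bimodule
$\hat X=\hat A'/\hat A$. It follows that $\End_{\hat A}(\hat M)^\op$ lifts
$B'$, and the same argument applies to its quotient $\hat Y$ by $\hat B$.
This yields the two decompositions.

If $K\hat B$ is semisimple, then so is $K\hat A'$. Any $K\hat A$-module $V$
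is a direct summand of $K\hat A'\otimes_{K\hat A}V$. The latter is
projective over $K\hat A'$, hence over $K\hat A$. Thus $K\hat A$ is
semisimple.
\end{proof}

If $A$ and $B$ are graded, choose primitive idempotents $e_1,\dots,e_m$ in
$A$ and $f_1,\dots,f_n$ in $B$, of degree zero, which represent the
isomorphism classes of projective indecomposable modules. The {\it graded
Cartan matrices} are
$$C_A(q)=([e_iAe_j])_{i,j},\qquad C_B(q)=([f_iBf_j])_{i,j}.$$

\begin{Lemma} \label{positive}
Suppose that $A$ has a $\Z/N$-graded lift $\hat A$ with $K\hat A$
semisimple. Then $C_A(\zeta)$ is a positive semidefinite Hermitian matrix
for every $\zeta\in\C$ with $\zeta^N=1$. The same holds for $B$ in place
of $A$.
\end{Lemma}

\begin{proof}
The category of $\Z/N$-graded $K\hat A$-modules is semisimple, since the
degree zero component of a retraction onto a graded submodule is again a
retraction. Hence the dimension of the space of homomorphisms of degree
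zero defines a positive definite symmetric form on its Grothendieck group.

Lift $e_i$ to an idempotent $\hat e_i$ of degree zero in $\hat A$. Consider
the shifts of the modules $K\hat A\hat e_i$ by the elements $s\in\Z/N$.
Their Gram matrix $\Gamma$ is positive semidefinite. Its entry in position
$((i,s),(j,t))$ is the dimension of the component of $e_iAe_j$ of degree
$s-t$ modulo $N$. For $v\in\C^m$ set $w_{(i,s)}=v_i\zeta^{-s}$. Then
$N\,v^*C_A(\zeta)v=w^*\Gamma w\geq0$, as required.
\end{proof}

Suppose that $M$ is a graded bimodule. Then $X$ and $Y$ are graded, and we
define matrices $U$, $W$, $R$, $S$ with entries in $\N_0[q,q^{-1}]$ by
$$Mf_j\cong\bigoplus_iU_{ij}\cdot Ae_i,\qquad
e_iM\cong\bigoplus_jW_{ij}\cdot f_jB,$$
$$X\cong\bigoplus_{i,j}R_{ij}\cdot(Ae_i\tenk e_jA),\qquad
Y\cong\bigoplus_{i,j}S_{ij}\cdot(Bf_i\tenk f_jB).$$

\begin{Lemma} \label{relations}
Suppose that $M$ is graded and that $B$ has a symmetrising form of degree
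$a$. Then
\begin{gather}
C_AU=WC_B,\qquad UW^*=I+RC_A,\qquad U^*W=I+C_BS, \label{rel}\\
C_A^*=q^{-a}C_A,\qquad C_B^*=q^{-a}C_B,\qquad S^*=q^aS. \label{herm}
\end{gather}
\end{Lemma}

\begin{proof}
Both sides of the first equation in (\ref{rel}) are equal to
$([e_iMf_j])_{i,j}$. For the second, we have
$$A'e_i\cong\Hom_{B^\op}(e_iM,M)\cong\bigoplus_j\bar W_{ij}\cdot Mf_j
\cong\bigoplus_h(UW^*)_{hi}\cdot Ae_h ,$$
and also $A'e_i\cong Ae_i\oplus Xe_i$, where
$Xe_i\cong\bigoplus_h(RC_A)_{hi}\cdot Ae_h$. The third follows in the same
way from $f_jB'\cong\Hom_A(Mf_j,M)\cong\bigoplus_i\bar U_{ij}\cdot e_iM$.

The algebra $A'$ has a symmetrising form of degree $a$. Thus
$A\oplus X\cong q^a\cdot(A^\vee\oplus X^\vee)$ as graded $A$-$A$-bimodules.
The bimodules $X$ and $X^\vee$ are projective, while $A$ and $A^\vee$ are
indecomposable and not projective. Hence $A\cong q^a\cdot A^\vee$; that is,
$A$ has a symmetrising form of degree $a$. This gives the first two
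equations in (\ref{herm}).

It follows that $B'$ has a symmetrising form of degree $a$, and cancelling
$B$ yields $Y\cong q^a\cdot Y^\vee$. Since
$(Bf_i\tenk f_jB)^\vee\cong q^{-2a}\cdot(Bf_j\tenk f_iB)$, we get
$S_{ji}=q^{-a}\bar S_{ij}$, which is the last equation.
\end{proof}

Adjoin a square root $z$ of $q$, with $\bar z=z^{-1}$. The following
proposition is the main step.

\begin{Proposition} \label{signature}
With the hypotheses of lemma \ref{relations}, the matrix
$$\Omega(z)=\begin{pmatrix} z^{-a}C_A & W\\ W^* & z^aS\end{pmatrix}$$
is Hermitian and invertible over $\Z[z,z^{-1}]$. Let $\xi\in\C$ with
$|\xi|=1$. If the matrices $\xi^{-a}C_A(\xi^2)$ and $\xi^{-a}C_B(\xi^2)$
are both positive semidefinite, then $\Omega(\xi)$ has signature $m-n$. If
they are both negative semidefinite, then $\Omega(\xi)$ has signature
$n-m$.
\end{Proposition}

\begin{proof}
By (\ref{herm}), the matrix $\Omega$ is Hermitian. Taking conjugate
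transposes in (\ref{rel}) and using (\ref{herm}) yields
$WU^*=I+q^{-a}C_AR^*$ and $W^*U=I+SC_B$. Therefore
$$\begin{pmatrix} z^{-a}C_A & W\\ W^* & z^aS\end{pmatrix}
\begin{pmatrix} -z^{-a}R^* & U\\ U^* & -z^{-a}C_B\end{pmatrix}
=\begin{pmatrix} I & 0\\ \ast & I\end{pmatrix}.$$
Thus $\Omega$ is invertible over $\Z[z,z^{-1}]$, and the lower right block
of $\Omega^{-1}$ is $-z^{-a}C_B$.

Suppose that both matrices in the statement are positive semidefinite.
Then the non-degenerate Hermitian form $\Omega(\xi)$ is non-negative on a
subspace of dimension $m$. Such a subspace intersects any negative definite
subspace trivially, so $\Omega(\xi)$ has at most $n$ negative eigenvalues.
Likewise $\Omega(\xi)^{-1}$ is non-positive on a subspace of dimension $n$,
so $\Omega(\xi)$ has at most $m$ positive eigenvalues. As $\Omega(\xi)$ has
size $m+n$, its signature is $m-n$. The second case follows by applying the
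same argument to $-\Omega(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Since $a\neq0$, the algebra $B$ is not simple, so the above notation
applies. Multiplying the degrees of $B$ by $c$ replaces $a$ and $N$ by $ca$
and $cN$, and preserves the hypotheses. By lemma \ref{grading} we may
therefore assume that $A$ and $M$ are graded. By lemmas \ref{lift} and
\ref{positive}, the matrices $C_A(\zeta)$ and $C_B(\zeta)$ are positive
semidefinite whenever $\zeta^N=1$.

Proposition \ref{signature} now shows that $\Omega(1)$ has signature $m-n$.
Let $\xi$ be a primitive complex $2N$-th root of unity. Then $\xi^2$ is an
$N$-th root of unity, and $\xi^{-a}=-1$ because $a/N$ is odd. Hence
$\Omega(\xi)$ has signature $n-m$. But $\Omega$ is Hermitian and invertible
at every point of the unit circle, so its signature is constant on the
circle. Thus $m-n=n-m$, and hence $m=n$.
\end{proof}

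We next construct gradings and lifts for blocks with a normal abelian
$p$-subgroup. From here on $\CO$ is the ring of Witt vectors of $k$, unless
stated otherwise.

\begin{Proposition} \label{semidirect}
Let $G=D\rtimes H$ be a finite group, where $D$ is an abelian $p$-group and
$H/C_H(D)$ has order prime to $p$. Suppose that the $kH$-module
$k\otimes_\Z D$ has a simple direct summand of odd dimension. Then every
block algebra of $kG$ satisfies the hypotheses of theorem \ref{criterion}.
\end{Proposition}

\begin{proof}
The group $D$ is a direct product of $H$-stable homocyclic groups on whose
Frattini quotients $H$ acts irreducibly \cite[Chapter 5, \S 2]{Gor}. We
keep one factor which gives rise to a summand of odd dimension, and absorb
the others into $H$. So we may assume that $D$ is homocyclic, of exponent
$\nu$ and rank $r$, and that $H$ acts irreducibly on $D/D^p$. Then
$V=k\otimes_\Z D$ is a direct sum of pairwise non-isomorphic simple
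$kH$-modules, all of the same odd dimension $e$.

Identify $V$ with $J(kD)/J(kD)^2$ and choose an $H$-equivariant section
$V\to J(kD)$. Every element of $J(kD)$ has $\nu$-th power zero. Comparing
dimensions, we get an $H$-equivariant isomorphism
$$kD\cong\mathrm{Sym}(V)/(v^\nu\ |\ v\in V).$$
Let $\iota:V\to\mathrm{Sym}^\nu(V)$ be the $k$-linear map sending $v$ to
$v^\nu$ for all $v\in D/D^p$. This is an isomorphism of $kH$-modules onto
the space of all $\nu$-th powers of elements of $V$. The semilinear
bijection $v\mapsto\iota^{-1}(v^\nu)$ of $V$ commutes with $H$, so it
permutes the simple summands of $V$. Let $V_0,V_1,\dots,V_{f-1}$ be one
cycle of this permutation, in this order.

Place $V_j$ in degree $\nu^j$, and place the other simple summands of $V$,
as well as $H$, in degree zero. This defines gradings on $kD$ and $kG$. Set
$N=\nu^f-1$. Then $\iota$ preserves degrees modulo $N$. The socle of $kD$
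lies in the top degree, which is
$$a=(\nu-1)\,e\,(1+\nu+\dots+\nu^{f-1})=eN .$$
Let $b$ be a block idempotent of $kG$. It has degree zero, since it is
fixed by the connected group $\Gm$. As $kGb$ is free as a $kD$-module, the
socle of $kD$ does not annihilate $b$. So the lowest and highest degrees
occurring in $kGb$ are $0$ and $a$. Since $kGb$ is indecomposable and
symmetric, it has a homogeneous symmetrising form, and its degree must be
$a$.

It remains to construct the lift. Since $H$ acts through a group of order
prime to $p$, we can lift $V$ to a graded $\CO H$-lattice $\hat V$. For the
same reason we can lift $\iota$ to an equivariant map
$\hat\iota:\hat V\to\mathrm{Sym}^\nu(\hat V)$ which preserves degrees
modulo $N$. Let $T$ be the quotient of the power series algebra
$\CO[[\hat V]]$ by the ideal generated by the elements $\hat\iota(v)-pv$,
where $v\in\hat V$. Then $T$ is $\Z/N$-graded, $H$ acts on $T$, and
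$T/pT\cong kD$.

Let $x_1,\dots,x_r$ be a basis of $\hat V$ lifting a basis of $D/D^p$. The
relations of $T$ take the form
$$g_i=x_i^\nu+ph_i-px_i\qquad(1\leq i\leq r),$$
where the $h_i$ are forms of degree $\nu$ in the $x_j$. The elements
$g_1,\dots,g_r,p$ are a system of parameters of the regular local ring
$\CO[[x_1,\dots,x_r]]$, hence a regular sequence. Thus $T$ is free of
finite rank over $\CO$. The Jacobian matrix of the $g_i$ is $-p$ times a
matrix congruent to $I$ modulo $(x_1,\dots,x_r)$. Hence $KT$ is an \'etale
$K$-algebra.

Therefore the skew group algebra $\Lambda=T\rtimes H$ is a $\Z/N$-graded
lift of $kG$, and $K\Lambda$ is semisimple by Maschke's theorem. Lift $b$
to an idempotent $\hat b$ of degree zero in $\Lambda$. The spaces
$\hat b\Lambda(1-\hat b)$ and $(1-\hat b)\Lambda\hat b$ vanish modulo $p$,
so they vanish, and $\hat b$ is central. Then $\Lambda\hat b$ is the
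required lift of $kGb$.
\end{proof}

The group algebra of a $p$-group need not have a suitable grading. In this
case we combine lemma \ref{lift} with the following version of Feit's
coherence argument.

\begin{Lemma} \label{coherence}
Let $P$ be a non-trivial finite $p$-group and $L$ the lattice of
generalised characters of $P$ of degree zero. Let $\tau:L\to\Z^t$ be an
isometric embedding whose image is orthogonal to a vector with positive
coordinates. Then the elements of $\tau(L)$ involve, altogether, at most
$|\Irr(P)|$ of the standard basis vectors.
\end{Lemma}

\begin{proof}
Let $\chi_1,\chi_2,\dots$ be the irreducible characters of $P$, with
degrees $1=d_1\leq d_2\leq\cdots$. The elements $\chi_i-d_i\chi_1$, for
$i>1$, form a basis of $L$. Call $s$ {\it good} if there are orthonormal
vectors $\epsilon_1,\dots,\epsilon_s$ in $\Z^t$ such that
$\tau(\chi_i-d_i\chi_1)=\epsilon_i-d_i\epsilon_1$ for $i\leq s$.

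By the hypothesis on $\tau$, every vector of norm $2$ in $\tau(L)$ is a
difference of two standard basis vectors. In a family of such differences
with pairwise inner products $1$, either all positive terms or all negative
terms coincide. Hence $s=|P:P'|$ is good.

Suppose that $s$ is good and $|P:P'|\leq s<|\Irr(P)|$. Set $d=d_{s+1}$,
$\sigma=\sum_{i\leq s}d_i^2$ and $v=\tau(\chi_{s+1}-d\chi_1)$. Since
$\sigma=|P|-\sum_{i>s}d_i^2$, the integer $\sigma$ is a positive multiple
of $d^2$. The vector $v+d\epsilon_1$ is orthogonal to all
$\epsilon_i-d_i\epsilon_1$ with $i\leq s$. Therefore
$$v=-d\epsilon_1+c\sum_{i\leq s}d_i\epsilon_i+w ,$$
where $c\in\Z$ and $w$ is orthogonal to the $\epsilon_i$. Taking norms
gives
$$c^2\sigma-2cd+\langle w,w\rangle=1 .$$
If $\sigma>2d+1$, this forces $c=0$ and $\langle w,w\rangle=1$, so $s+1$ is
good. Thus either $|\Irr(P)|$ is good, and we are done, or we meet the case
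$\sigma\leq2d+1$.

In that case $d=2$ and $\sigma=s=|P:P'|=4$. Then $P$ is dihedral,
semidihedral or generalised quaternion, so $d_i=2$ for all $i\geq5$. The
norm equation still gives $\langle w,w\rangle=1$. For $i>5$ the vector
$\tau(\chi_i-\chi_5)$ has norm $2$ and is orthogonal to all differences of
$\epsilon_1,\dots,\epsilon_4$, so it involves none of these four vectors.
Its inner product with $v$ is $-1$, so it involves $w$. Hence it involves
only one further basis vector, and the result follows.
\end{proof}

\begin{Proposition} \label{pgroup}
Let $P$ be a non-trivial finite $p$-group and $B=kP$. Then $A$ has a unique
isomorphism class of simple modules.
\end{Proposition}

\begin{proof}
Give $A$, $B$, $M$ the trivial gradings, so that the matrices in lemma
\ref{relations} have integer entries. If $C_Av=0$, then
$C_BW^*v=U^*C_Av=0$. Since $C_B=(|P|)$, we get $W^*v=0$, and so
$v=UW^*v-RC_Av=0$. Thus $C_A$ is non-singular.

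Apply lemma \ref{lift} with $N=1$ and $\hat B=\CO P$. After replacing $\CO$
by a finite extension, we may assume that $K\hat A$ and $KP$ are split
semisimple. The $\CO$-algebra $\End_{\hat B^\op}(\hat M)$ is symmetric, so
the bimodule $\hat A\oplus\hat X$ is isomorphic to its $\CO$-dual. As in
the proof of lemma \ref{relations}, the Krull--Schmidt theorem implies that
$\hat A$ is a symmetric $\CO$-algebra.

Equip $\Z\Irr(P)$ and $\Z\Irr(K\hat A)$ with the inner products for which
the irreducible characters are orthonormal. Call a generalised character
{\it projective} if it is an integral combination of characters of
projective lattices. Let $L$ and $L_A$ be the orthogonal complements of the
projective characters in $\Z\Irr(P)$ and $\Z\Irr(K\hat A)$. Then $L$ is the
lattice in lemma \ref{coherence}.

The functors $\hat M\otimes_{\hat B}-$ and $\Hom_{\hat A}(\hat M,-)$ induce
adjoint maps $\tau$ and $\tau^*$ between $\Z\Irr(P)$ and $\Z\Irr(K\hat A)$.
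Both preserve projective characters, so $\tau(L)\subseteq L_A$ and
$\tau^*(L_A)\subseteq L$. The maps $\tau\tau^*-\Id$ and $\tau^*\tau-\Id$
are induced by the projective bimodules $\hat X$ and $\hat Y$. Hence their
values are projective, and they vanish on $L_A$ and $L$, respectively. Thus
$\tau$ restricts to an isometry from $L$ onto $L_A$.

We show that every $\psi\in\Irr(K\hat A)$ is involved in some element of
$L_A$. If not, then $\psi$ is orthogonal to $L_A$, so $\tau^*(\psi)$ is
orthogonal to $L$. Hence $\tau^*(\psi)$ is an integral multiple of the
regular character of $P$. Therefore $\tau\tau^*(\psi)$ is projective, and
so is $\psi$. Write $\psi=\sum_ic_i\Phi_i$, where $c_i\in\Z$ and $\Phi_i$
is the character of $\hat A\hat e_i$, for idempotents $\hat e_i$ lifting
the $e_i$. Set $x=\sum_ic_i\hat e_i$. Then
$\chi(x)=\langle\chi,\psi\rangle$ for all $\chi\in\Irr(K\hat A)$.

Let $s=\sum_\chi\sigma_\chi\chi$ be a symmetrising form of $\hat A$. Then
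$\sigma_\psi=s(x)$ lies in $\CO$. If $\epsilon$ is the central primitive
idempotent of $K\hat A$ belonging to $\psi$, then
$s(\epsilon y)=\sigma_\psi\psi(y)\in\CO$ for all $y\in\hat A$. Thus
$\epsilon\in\hat A$. Since $\hat A$ is indecomposable, $\psi$ is the only
irreducible character of $K\hat A$. This gives $L_A=\{0\}$, a
contradiction.

The lattice $L_A$ is orthogonal to the regular character of $K\hat A$, so
lemma \ref{coherence} applies. It shows that
$|\Irr(K\hat A)|\leq|\Irr(P)|$. As $L_A$ has rank $|\Irr(P)|-1$, the
projective characters of $\hat A$ span a lattice of rank at most one. The
Gram matrix of $\Phi_1,\dots,\Phi_m$ is the non-singular matrix $C_A$, and
hence $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $B$ is simple there is nothing to prove. The validity of the conjecture
for $B$ depends only on the Morita equivalence class of $B$. A nilpotent
block with defect group $P$ is Morita equivalent to $kP$ by \cite{Pu88}, so
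(i) follows from proposition \ref{pgroup}.

By \cite{Ku}, a block as in (ii) is Morita equivalent to a block of
$k(D\rtimes\tilde E)$, where $\tilde E$ is a central extension of the
$p'$-group $E$ by a cyclic $p'$-group acting trivially on $D$. Thus
proposition \ref{semidirect} and theorem \ref{criterion} apply. The
dimension of $k\otimes_\Z D$ is the rank of $D$, the dimensions of the
simple $kE$-modules divide $|E|$, and $|E|$ is odd if $p=2$. This implies
the last assertion in (ii).

Let $B$ be a block of weight $w$ of the symmetric group of degree $l$. By
\cite{BrKl}, $B$ is graded, and is generated by orthogonal idempotents
$e(\mathbf i)$ of degree $0$, indexed by sequences
$\mathbf i\in(\Z/p)^l$, by elements $y_r$ of degree $2$ commuting with the
$e(\mathbf i)$, and by elements
$\psi_re(\mathbf i)=e(s_r\mathbf i)\psi_r$. Here $s_r$ interchanges the
entries $i_r$ and $i_{r+1}$. The degree of $\psi_re(\mathbf i)$ is odd
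precisely when $p$ is odd and $i_{r+1}=i_r\pm1$. By \cite{HuMa}, $B$ has a
symmetrising form of degree $2w$.

For $p=2$ set $c(\mathbf i)=0$. For $p$ odd let $c(\mathbf i)$ be the
number of pairs $s<t$ with $i_t=i_s+1$. In both cases the degree of
$\psi_re(\mathbf i)$ has the same parity as
$c(s_r\mathbf i)-c(\mathbf i)$. We therefore obtain a new $\Z$-grading of
$B$ by assigning to an element of $e(\mathbf i)Be(\mathbf j)$ of degree $d$
the degree $\frac12(d+c(\mathbf i)-c(\mathbf j))$. The symmetrising form
vanishes on $e(\mathbf i)Be(\mathbf j)$ for $\mathbf i\neq\mathbf j$, so
its new degree is $w$. If $w$ is odd, then theorem \ref{criterion} applies,
with $N=1$ and $\hat B$ the corresponding block over $\CO$. This proves
(iii).

In (iv) we may assume, by the above, that $B_1$ satisfies the hypotheses of
theorem \ref{criterion}, with a lift $\hat B_1$ over $\CO$. Place $B_2$ and
the corresponding block $\hat B_2$ over $\CO$ in degree zero. Then
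$B_1\tenk B_2$ is indecomposable, and satisfies the same hypotheses with
the lift $\hat B_1\otimes_\CO\hat B_2$.
\end{proof}

\begin{Remark}
If the conjecture holds for $B$, then it holds for every algebra which is
stably equivalent of Morita type to $B$. Thus theorem \ref{main} extends to
any block which is stably equivalent of Morita type to a Brauer
correspondent as in (ii), and it shows that the two blocks have the same
number of simple modules. Such an equivalence exists, by a theorem of Puig
\cite{Pu91}, whenever $D$ is abelian and $E$ acts freely on
$D\setminus\{1\}$. It also exists, by a theorem of Rouquier reproduced in
\cite{KKL}, when $D$ is elementary abelian of order $8$. In that case the
number of simple modules was determined in \cite{KKL} using the
classification of finite simple groups. More generally, by theorem
\ref{main}, Brou\'e's abelian defect group conjecture implies the
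Auslander--Reiten conjecture for all $2$-blocks with abelian defect groups.
\end{Remark}

\begin{Remark}
The parity condition in theorem \ref{criterion} is essential to the proof:
if $a/N$ is even, then the two computations of the signature give the same
value $m-n$, and nothing follows. We have not been able to remove this
condition. In particular, our arguments do not settle the conjecture for
$k((C_3\times C_3)\rtimes Q_8)$ in characteristic $3$, nor for the blocks
of even weight of symmetric groups in general.
\end{Remark}

\bigskip

\end{document}
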